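\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Br}{\mathcal{B}}
\newcommand{\br}{\mathsf{b}}
\newcommand{\Dat}{\mathcal{T}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Runge approximation and inclusions]{Runge approximation and recovery of superconductive and insulating inclusions for the $p$-conductivity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

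\begin{document}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$, and $n\geq2$.
We show that the Dirichlet-to-Neumann map of $\dive(\sigma\abs{\nabla u}^{p-2}\nabla u)=0$, measured on an arbitrarily small piece of the boundary, determines the outer shape of Lipschitz inclusions of zero and infinite conductivity, the type of each inclusion, and an unknown smooth conductivity around them.
When the background is known, a monotonicity test reconstructs the inclusions.
The main tool is a Runge approximation theorem for the non-linear equation.
In particular, a function which is $p$-harmonic near a compact set with connected complement is a limit of entire $p$-harmonic functions on that set.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of the coefficient in the equation
\begin{equation}\label{eq:pde}
\dive(\sigma\abs{\nabla u}^{p-2}\nabla u)=0
\end{equation}
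in a bounded Lipschitz domain $\Omega\subset\R^n$, $n\geq2$.
Here~$u$ is the voltage in a material whose current depends on the field by a power law.
The material may contain insulators, where $\sigma=0$, and superconductors, where $\sigma=\infty$.
Unless we say otherwise, $1<p<\infty$ and $p\neq2$.

An inclusion hides everything that it encloses.
The most one can ask of boundary measurements is therefore the visible surface of the inclusions, their types, and the conductivity outside them.
We prove that all three are determined when that conductivity is smooth.
We fix the setting in section~\ref{sec:direct}, review earlier work in section~\ref{sec:known} and state the theorems in section~\ref{sec:new}.

\subsection{The direct problem}\label{sec:direct}

We use the framework of Brander, Ilmavirta and Kar~\cite{BIK}.
A measurable $\sigma\colon\Omega\to[0,\infty]$ is \emph{admissible} if $D_0=\sigma^{-1}(0)$ and $D_\infty=\sigma^{-1}(\infty)$ are open Lipschitz sets, possibly empty, the sets $\bar D_0$, $\bar D_\infty$, $\pa\Omega$ are disjoint, and $\log\sigma$ is bounded outside $D=D_0\cup D_\infty$.
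Put
\[
\En_\sigma(v)=\int_\Omega\sigma\abs{\nabla v}^p,\qquad
X_\sigma=\{v\in W^{1,p}(\Omega);\En_\sigma(v)<\infty\},
\]
with $0\cdot\infty=0$, and
\[
J(\xi)=\abs{\xi}^{p-2}\xi,\qquad
A(\xi)=\abs{\xi}^{2-p}DJ(\xi)=I+(p-2)\frac{\xi\otimes\xi}{\abs\xi^2}.
\]
A function $u\in X_\sigma$ is a \emph{solution} in an open set $\omega\subset\Omega$ if $\int\sigma J(\nabla u)\cdot\nabla\phi=0$ for all $\phi\in X_\sigma\cap W^{1,p}_0(\omega)$.
By \cite[Theorem~1.1]{BIK}, the energy has a minimizer~$u^f$ with any given trace~$f$, and the minimizers are exactly the solutions in~$\Omega$.
The Dirichlet-to-Neumann map (DN map) is $\langle\Lambda_\sigma f,g\rangle=\int\sigma J(\nabla u^f)\cdot\nabla\bar g$, where $\bar g\in X_\sigma$ extends~$g$.
The minimal energy $E_\sigma(f)=\langle\Lambda_\sigma f,f\rangle$ has derivative~$p\Lambda_\sigma$.

For a non-empty open $\Gamma\subset\pa\Omega$, the local map~$\Lambda_\sigma^\Gamma$ is the restriction of this pairing to $f,g$ with compact support in~$\Gamma$.
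Knowing it is the same as knowing~$E_\sigma$ on the space~$\Dat$ spanned by these traces and the constants.

A component of $\Omega\setminus\bar D_0$ which does not reach~$\pa\Omega$ can be absorbed in~$D_0$ without changing the DN map, and we always do so.
We ignore the values of functions in~$D_0$, also in norms and in statements about convergence.
Then the Poincar\'e inequality holds for functions with zero trace, and $f\mapsto u^f$ is single-valued, continuous and order preserving.

Where~$\sigma$ is smooth and positive, solutions satisfy local $C^{1,\theta}$ estimates, and these hold up to a smooth piece of the boundary carrying smooth data~\cite{Lie}.
There, solutions are smooth away from their critical points.
Finally, we write $\br(\xi,\eta)=\abs{\xi+\eta}^p-\abs\xi^p-pJ(\xi)\cdot\eta$ and recall that
\begin{equation}\label{eq:b}
\br(\xi,\eta)\asymp(J(\xi+\eta)-J(\xi))\cdot\eta\asymp(\abs\xi+\abs\eta)^{p-2}\abs\eta^2.
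\end{equation}

\subsection{Known results}\label{sec:known}

For $p=2$ and a constant background, the probe method recovers a superconductive inclusion \cite[Theorem~1.2]{BIK}.
Candiani, Dard\'e, Garde and Hyv\"onen~\cite{CDGH} reconstruct both types of inclusions at once from local data, for $p=2$ and a known background.
These arguments rest on Runge approximation or localized potentials, which come from linear duality and unique continuation.

For $p\neq2$ the inverse problem was posed by Salo and Zhong~\cite{SZ}, who used the oscillating solutions of Wolff~\cite{Wo} to find~$\sigma$ on the boundary.
The same solutions give the convex hull of a finite inclusion in a constant background~\cite{BKS,BHKS}.
For inclusions which are all insulating or all superconductive, \cite{BIK} obtains a set containing the convex hull, and names the lack of a Runge property as the reason why the probe method is unavailable.
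See~\cite{PMT} for recent work on non-linear monotonicity methods.

More is known when there are no inclusions and the whole boundary is accessible.
Ordered conductivities are treated in~\cite{GKS}.
C\^arstea and Feizmohammadi~\cite{CF} proved uniqueness for smooth positive conductivities in the plane, and Lin and Lin~\cite{LL} proved local rigidity results for $n\geq3$.
Very recently Qiu, Xu, Zhao and Zhou~\cite{QXZZ} proved uniqueness for all smooth positive conductivities when $n\geq3$; they report that Colbrook states the same theorem independently.
Their proof linearizes at a solution with no critical points in~$\bar\Omega$.
A smooth inclusion rules out such a solution.
On an insulator the voltage has a maximum, and on a superconductor the normal current has mean zero, so in both cases the gradient vanishes somewhere on the surface.

\subsection{New results}\label{sec:new}

For connected~$\Gamma$, let~$G_\sigma$ be the component of $\Omega\setminus\bar D$ adjacent to~$\Gamma$.

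\begin{theorem}\label{thm:main}
Let $n\geq2$, $1<p<\infty$ and $p\neq2$.
Let $\Gamma\subset\pa\Omega$ be non-empty, open, connected and smooth.
Let $\sigma_1,\sigma_2$ be admissible, with $\sigma_j\in C^\infty(G_{\sigma_j}\cup\Gamma)$.
If $\Lambda^\Gamma_{\sigma_1}=\Lambda^\Gamma_{\sigma_2}$, then
\begin{enumerate}
\item $G_{\sigma_1}=G_{\sigma_2}\eqqcolon G$,
\item $\sigma_1=\sigma_2$ in~$G$, and
\item each point of $\pa G\cap\Omega$ lies on~$\pa D_0$ for both conductivities or on~$\pa D_\infty$ for both.
\end{enumerate}
\end{theorem}

If~$\pa\Omega$ is connected, nothing more can be recovered.
Indeed, each component of $\Omega\setminus\bar G$ then has connected boundary, so it is lined by an inclusion of one type and minimizers spend no energy in it.
Hence (1)--(3) imply $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$.
When $D=\emptyset$, the theorem extends the uniqueness results of~\cite{CF,QXZZ} from full data to an arbitrary patch.

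In a known background we have the non-linear counterpart of the test in~\cite{CDGH}.
Call an open Lipschitz set $C\Subset\Omega$ a \emph{test set} if $\Omega\setminus\bar C$ is connected.

\begin{theorem}\label{thm:test}
Let $\gamma>0$ be smooth near~$\bar\Omega$ and let $\Gamma\subset\pa\Omega$ be non-empty and open.
Let~$\sigma$ be admissible, with $\sigma=\gamma$ outside~$D$ and $\Omega\setminus\bar D$ connected.
For a test set~$C$, let~$E_C^0$ and~$E_C^\infty$ be the minimal energies for the conductivity~$\gamma$ changed to~$0$ and to~$\infty$ in~$C$.
Then $D\subset C$ if and only if
\[
E_C^0(f)\leq E_\sigma(f)\leq E_C^\infty(f)\quad\text{for all }f\in\Dat.
\]
Thus~$D$ is the smallest test set for which these inequalities hold.
\end{theorem}

Both theorems depend on the following Runge property.

\begin{theorem}\label{thm:runge}
Let~$\sigma$ be admissible.
Let $U\subset\R^n$ be an open set each of whose components meets $\R^n\setminus\bar\Omega$, and suppose that $\sigma|_{U\cap\Omega}$ extends to a smooth positive function on~$U$.
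Let $K\subset U$ be compact and let $h\in X_\sigma$ be a solution in $\Omega\setminus K$.
Then there are solutions~$u_k$ in~$\Omega$ with $u_k=h$ on $\pa\Omega\setminus U$ and $\norm{u_k-h}_{W^{1,p}(\Omega\setminus U)}\to0$.
\end{theorem}

\begin{corollary}\label{cor:entire}
Let $K\subset\R^n$ be compact with connected complement.
Every function which is $p$-harmonic near~$K$ is a limit in~$C^1(K)$ of $p$-harmonic functions on~$\R^n$.
\end{corollary}

The idea behind theorem~\ref{thm:runge} is that a strong Wolff wave changes the medium seen by a weaker signal.
The linearized equation has a large drift, proportional to $p-2$, which carries voltages (if $p>2$) or currents (if $p<2$) through the wave almost undistorted.
Sections~\ref{sec:wolff} and~\ref{sec:runge} make this precise, and section~\ref{sec:inclusions} proves theorem~\ref{thm:test}.
In section~\ref{sec:background} we use large localized solutions as artificial superconductors or insulators, and this leads to theorem~\ref{thm:main}.

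We do not use unique continuation, nor uniqueness in the anisotropic Calder\'on problem~\cite{OA}.
The method needs $p\neq2$, and it does not reach backgrounds which are merely measurable.

\section{Wolff solutions with logarithmic phase}\label{sec:wolff}

Wolff solutions with linear phase for a variable conductivity are constructed in \cite[Section~2]{QXZZ}, following a suggestion in~\cite{GKS}.
We need solutions which grow towards the centre of a ball, together with the form of their linearization.
The scheme of this section (a modulated expansion, adapted coordinates and a convexified Carleman estimate) is the same as in~\cite{QXZZ}.

\subsection{The planar solution}

Let $w\not\equiv0$ solve
\[
((p-1)w'^2+w^2)w''+((2p-3)w'^2+(p-1)w^2)w=0.
\]
Then~$w$ is smooth and periodic, $(w,w')$ never vanishes, and $W_0(y)=e^{y_1}w(y_2)$ is $p$-harmonic in~$\R^2$; see~\cite{Wo} and \cite[Lemma~3.1]{SZ}.
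Define $s$ and~$\alpha$ by
\[
\nabla W_0=e^{s}(\cos\alpha,-\sin\alpha).
\]
Then $s-y_1$ is a periodic function of~$y_2$, the angle~$\alpha$ depends only on~$y_2$, and
\[
m\coloneqq\alpha'(y_2)=\frac{p-1}{\cos^2\alpha+(p-1)\sin^2\alpha}>0.
\]
A period in~$y_2$ corresponds to~$2\pi$ in~$\alpha$, and $\alpha-k_0y_2$ is periodic for some $k_0>0$.
The map $y\mapsto(s,\alpha)$ and its inverse have bounded derivatives of all orders.

\begin{lemma}\label{lem:planar}
The linearization of $A(\nabla u):\nabla^2u$ at~$W_0$ is
\[
L_0=m\bigl(\pa_s^2+(p-2)\pa_s+(p-1)\pa_\alpha^2\bigr).
\]
If $A=A(\nabla W_0)$ and~$\langle\cdot\rangle$ is the mean in~$y_2$, then
\begin{equation}\label{eq:means}
\langle J(\nabla W_0)\cdot e_1\rangle=0,\qquad
\langle e^{(p-2)s}A\nabla\alpha\cdot e_1\rangle=0,\qquad
A\nabla s\cdot e_1=m.
\end{equation}
\end{lemma}

\begin{proof}
The components of $\xi=\nabla W_0$ are local coordinates annihilated by~$L_0$.
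Hence $L_0=HAH:\nabla_\xi^2$, where $H=\nabla^2W_0$.
Since $AH$ has zero trace, the Cayley--Hamilton theorem gives $HAH=\abs{\det H}(p-1)A^{-1}$.
Here $\abs{\det H}=me^{2s}$, and $(p-1)A^{-1}$ has eigenvalue~$1$ along~$\xi$ and $p-1$ across it.
Polar coordinates give the formula for~$L_0$.

The fields $J(\nabla W_0)$ and $e^{(p-2)s}A\nabla\alpha$ are divergence free, the second because $L_0\alpha=0$.
Each has the form $e^{cy_1}F(y_2)$ with $c\neq0$ and~$F$ periodic, so $\langle F_1\rangle=0$.
The principal part of~$L_0$ shows that $A\nabla s\cdot\nabla\alpha=0$ and $A\nabla s\cdot\nabla s=m$.
As $\nabla s-e_1$ is parallel to~$\nabla\alpha$, the last identity follows.
\end{proof}

\subsection{Variable conductivity}

Fix a centre in~$\R^n$ and an axis through it.
Off the axis, let~$e^{-x_1}$ be the distance to the centre, $x_2\in(0,\pi)$ the angle to the axis, and $z\in\sphere^{n-2}$ the remaining direction.
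(If $n=2$, derivatives in~$z$ are absent.)
The Euclidean metric is $e^{-2x_1}\mathsf g$, where $\mathsf g=dx_1^2+dx_2^2+\sin^2x_2\,dz^2$.
With derivatives taken in~$\mathsf g$, and away from critical points, the left side of~\eqref{eq:pde} is a positive multiple of
\[
N(u)=A(\nabla u):\nabla^2u+\nabla\log\bigl(\sigma e^{(p-n)x_1}\bigr)\cdot\nabla u.
\]

\begin{proposition}\label{prop:wolff}
Let~$\sigma$ be smooth and positive near a compact set~$Q$ off the axis.
There are phases $\varphi=x_1+\tau^{-1}\varphi_1+\cdots$ and $\psi=x_2+\tau^{-1}\psi_1+\cdots$, polynomial in~$\tau^{-1}$ with smooth coefficients, with the following property.
Put $y=\tau(\varphi,\psi)$ and use $(s(y),\alpha(y),z)$ as coordinates.
For large~$\tau$ there is a solution~$W$ of $N(W)=0$ near~$Q$ with
\begin{equation}\label{eq:W}
W=O(\tau^{-1}e^s),\qquad\nabla W=(\nabla W_0)(y)+O(\tau^{-1}e^s),\qquad\nabla^2W=O(\tau e^s).
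\end{equation}
The linearization of~$N$ at~$W$ is
\begin{equation}\label{eq:L}
\begin{gathered}
L=\tau^2m\bigl(\pa_s^2+(p-2)\pa_s+T+\tau^{-1}R+\tau^{-2}R'\bigr),\\
T=(p-1)\pa_\alpha^2+(m\sin^2\psi)^{-1}\tau^{-2}\Delta_z.
\end{gathered}
\end{equation}
Here~$R$ and~$R'$ are second order operators in $\pa_s,\pa_\alpha,\tau^{-1}\nabla_z$ without terms of order zero.
The coefficients of~$R$ are smooth functions of $(x,\alpha)$ which are $2\pi$-periodic in~$\alpha$, and those of~$R'$ are uniformly bounded.
\end{proposition}

\begin{proof}
\textbf{An approximate solution.}
Let $\ell=2n+3$.
We look for $u_*=e^{\tau\varphi}Y(x,\tau\psi)$, where the phases have degree~$\ell$ in~$\tau^{-1}$ and $Y=w(\vartheta)+\sum_{k=1}^\ell\tau^{-k}Y_k(x,\vartheta)$ has the period of~$w$ in~$\vartheta$.
The expression $\tau^{-2}e^{-\tau\varphi}N(u_*)$ is a smooth function of $(x,\vartheta,\tau^{-1})$, evaluated at $\vartheta=\tau\psi$, and it vanishes at $\tau^{-1}=0$.
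Its $k$th Taylor coefficient in~$\tau^{-1}$ is
\begin{equation}\label{eq:cell}
e^{-y_1}L_0\Bigl(e^{y_1}Y_k(x,y_2)+c_1y_1W_0+c_2y_1\pa_2W_0\Bigr)\Big|_{y_2=\vartheta}+F_k(x,\vartheta),
\end{equation}
where~$x$ is a parameter, $F_k$ depends only on earlier terms, and
\[
c_1=\pa_1\varphi_k-\pa_2\psi_k,\qquad c_2=\pa_2\varphi_k+\pa_1\psi_k.
\]
To see how the new phases enter, apply $A(\nabla u):\nabla^2u$ to $u=e^{\xi\cdot y}w(\eta\cdot y)$.
The result is~$e^{\xi\cdot y}$ times a function of $\eta\cdot y$ which depends only on the Gram matrix of $\xi,\eta$ and vanishes when that matrix is scalar.
Its variation at $(e_1,e_2)$ is thus a combination of the two variations $\dot\xi=e_1$ and $\dot\eta=e_1$, with coefficients $c_1,c_2$.

We have $W_0=e^s\cos\alpha$ and $\pa_2W_0=-e^s\sin\alpha$, the difference $y_1-s$ is periodic, and
\[
L_0(e^sV(\alpha))=(p-1)me^s(V''+V),\qquad L_0(se^{s+i\alpha})=pme^{s+i\alpha}.
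\]
The range of $V\mapsto V''+V$ on periodic functions is complemented by $\cos\alpha$ and~$\sin\alpha$.
So~\eqref{eq:cell} vanishes for suitable smooth $c_1,c_2,Y_k$.
We then solve $(\pa_1+i\pa_2)(\varphi_k+i\psi_k)=c_1+ic_2$ near~$Q$ by a cutoff and the Cauchy transform, with~$z$ as a parameter.

The function $\tau^{-1}u_*$ satisfies~\eqref{eq:W}.
The linearization of $\tau^{-2}N$ at~$u_*$ is an operator in~$\tau^{-1}\nabla$ with coefficients smooth in $(x,\vartheta,\tau^{-1})$.
Its leading part is $L_0+(\tau\sin x_2)^{-2}\Delta_z$; there is no first order term in~$z$, as the planar block of~$A(\xi)$ is even in~$\xi_z$.
Since $x\mapsto(\varphi,\psi,z)$ differs from the identity by $O(\tau^{-1})$ in~$C^\infty$, the linearization~$L_*$ of~$N$ at~$u_*$ has the form~\eqref{eq:L}.

\textbf{A right inverse.}
In the rest of the proof norms refer to the metric~$\tau^2\mathsf g$.
In these norms the coefficients of $\tau^{-2}L_*$ have bounded derivatives.
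Let $P=\tau^{-2}m^{-1}e^{-s}L_*e^s$ and take adjoints for the measure $\tau^{n-2}\,ds\,d\alpha\,dz$.
Because~$m$ and~$\psi$ are functions of~$\alpha$, the operator~$T$ is symmetric and commutes with~$s$ and~$\pa_s$.
For $\mu\geq1$ put $l=p/2+\mu s/\tau^2$.
Then
\[
e^{\mu s^2/2\tau^2}P^*e^{-\mu s^2/2\tau^2}=P_++P_-+\tau^{-1}R'',
\]
where $P_+=\pa_s^2+l^2+T-(p-2)^2/4$ is symmetric and $P_-=-2l\pa_s-l'$ is antisymmetric.
As $\abs s\leq C\tau$, the norm of $R''\colon H^2\to L^2$ is bounded independently of~$\mu$ once $\tau\geq\tau_0(\mu)$.
The commutator is $[P_+,P_-]=4\mu\tau^{-2}(l^2-\pa_s^2)$.
Together with the ellipticity of~$P_+$ this gives
\[
\norm{(P_++P_-)v}_{L^2}^2\geq\norm{P_+v}_{L^2}^2+c\mu\tau^{-2}\norm v_{L^2}^2\geq c'\mu\tau^{-2}\norm v_{H^2}^2
\]
for~$v$ supported in a fixed neighbourhood of~$Q$.
Fix~$\mu$ so large that $\tau^{-1}R''$ is absorbed.
The weight is bounded, so $\norm v_{L^2}\leq C\tau\norm{P^*v}_{L^2}$.
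Hence~$P$ has a linear right inverse~$P^{-1}$ on~$L^2$ of norm~$O(\tau)$.
The volume is~$O(\tau^n)$, so by interior Schauder estimates $P^{-1}\colon C^{1/2}\to C^{2,1/2}$ has norm $O(\tau^{1+n/2})$, the target being taken on a smaller neighbourhood.

\textbf{Correction.}
Write $\tau^{-2}m^{-1}e^{-s}N(u_*+e^sr)=F+Pr+\mathcal Q(r)$.
Here $\norm F_{C^{1/2}}=O(\tau^{-\ell-1})$, and $\mathcal Q\colon C^{2,1/2}\to C^{1/2}$ vanishes at zero and has Lipschitz constant~$O(\delta)$ on a ball of small radius~$\delta$.
If~$\chi$ is a cutoff equal to one near~$Q$, then $r\mapsto-P^{-1}\chi(F+\mathcal Q(r))$ is a contraction of the ball of radius~$\tau^{-n-2}$.
Its fixed point gives $W=\tau^{-1}(u_*+e^sr)$.
The correction preserves~\eqref{eq:W} and changes only~$R'$ in~\eqref{eq:L}.
\end{proof}

\section{Runge approximation}\label{sec:runge}

Let~$\sigma$ and~$U$ be as in theorem~\ref{thm:runge}.
As in Runge's classical proof, we move the singularities in small steps.
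For compact $K,K'\subset U$, write $K\prec K'$ if every solution~$h$ in $\Omega\setminus K$ is a limit in $W^{1,p}(\Omega\setminus U)$ of solutions in $\Omega\setminus K'$ which equal~$h$ on $\pa\Omega\setminus U$.
This relation is transitive, and it holds when $K\subset K'$.

\begin{lemma}\label{lem:step}
Let~$B$ be a ball with $\bar B\subset U$, and let $K\subset U$ be a compact set whose interior contains a diameter of~$\bar B$.
Then $K\cup\bar B\prec K$.
\end{lemma}

\begin{proof}
We may assume that~$B$ has radius one.
Put $\omega=\Omega\setminus K$ and $\Sigma=\omega\cap\pa B$, and let~$h$ be a solution in $\omega\setminus\bar B$.
Use the coordinates of section~\ref{sec:wolff} with the centre of~$B$ and the given diameter as axis.
Then $x_1>0$ in~$B$, and the outer normal of~$B$ is~$-e_1$.
Choose $Q=[0,C_0-1]\times[\theta_0,\pi-\theta_0]\times\sphere^{n-2}$ to be a neighbourhood of $\bar\omega\cap\bar B$ in~$\bar B$, and take~$W$ from proposition~\ref{prop:wolff}.
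We will fix a small~$\eps$, then a large~$M$, and then let $\tau\to\infty$.

\textbf{Step 1: the Cauchy data of~$h$.}
For $\phi\in X_\sigma\cap W^{1,p}_0(\omega)$, extended by zero, let $\norm\phi=\norm{\nabla\phi}_{L^p(\Omega\setminus B)}$.
By the Poincar\'e inequality this controls the $W^{1,p}$ norm outside~$B$, and the trace map into $L^1(\pa B)$ is compact.
Let~$\mathcal Y$ be the completion in this seminorm.
It is reflexive, and traces of its elements vanish on $\pa B\setminus\Sigma$.

An element of~$\mathcal Y$ with zero trace on~$\Sigma$ is a limit of test functions vanishing near~$\bar B$, by a radial cutoff.
It is therefore annihilated by $\phi\mapsto\int_{\Omega\setminus B}\sigma J(\nabla h)\cdot\nabla\phi$.
By the Hahn--Banach theorem there is $q\in C_c^\infty(\Sigma)$ with
\begin{equation}\label{eq:q}
\Bigl|\int_{\Omega\setminus B}\sigma J(\nabla h)\cdot\nabla\phi-\int_\Sigma q\phi\Bigr|\leq\eps\norm\phi
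\end{equation}
for all~$\phi$.
Extend~$h$ to~$\R^n$ and mollify it in a small neighbourhood of~$\bar B$, changing it by less than~$\eps$ in~$W^{1,p}$.
We may thus assume that~$h$ is smooth near~$\bar B$ and that~\eqref{eq:q} holds with~$2\eps$.
We will not use the equation for~$h$ again.

\textbf{Step 2: transport.}
Put $\tilde x=(s/\tau,\alpha/(k_0\tau),z)$, so that $\tilde x=x+O(\tau^{-1})$.
There is a positive function~$Z$ such that every smooth~$a$ satisfies
\begin{equation}\label{eq:transport}
L\bigl(Za(\tilde x)\bigr)=\tau mZ\bigl(\abs{p-2}\pa_1a(\tilde x)+O(\tau^{-1})\bigr).
\end{equation}
If $p>2$, this follows from~\eqref{eq:L} with $Z=1$.
If $p<2$, put $\beta=2-p\in(0,1)$ and $r(x,\alpha)=e^{-\beta s}Re^{\beta s}$, and let~$\bar r(x)$ be the mean of~$r$ in~$\alpha$.
Choose a periodic $\chi(x,\alpha)$ and a positive~$b(x)$ with
\[
(p-1)\pa_\alpha^2\chi=\bar r-r,\qquad\beta\pa_1b+\bar rb=0,
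\]
and set $Z=e^{\beta s}b(\tilde x)(1+\tau^{-1}\chi(\tilde x,\alpha))$.
In $\tau^{-2}m^{-1}e^{-\beta s}L(Za)$ there is no term of order one, and the coefficient of~$\tau^{-1}$ is
\[
\beta\pa_1(ab)+(p-1)ab\,\pa_\alpha^2\chi+rab=\beta b\,\pa_1a.
\]
This proves~\eqref{eq:transport}.

\textbf{Step 3: barriers.}
Put $\lambda=Me^s$, so that $\lambda\geq cM$ in~$Q$.
Let $a_\pm=g(x_2,z)\pm\eps(C_0-x_1)$.
If $p>2$, we take $g=h|_{\pa B}$.
If $p<2$, the smooth function~$g$ is chosen in step~4, independently of~$M$ and~$\tau$.
Define $v_\pm=MW+\zeta_\pm$ in~$Q$, where
\[
\zeta_\pm=
\begin{cases}
a_\pm(\tilde x)&\text{if }p>2,\\
h+\tau^{-1}\bigl(M^\beta Za_\pm(\tilde x)\pm\lambda^{\beta^2}\bigr)&\text{if }p<2.
\end{cases}
\]
Then $v_-\leq v_+$.
Also $\abs{\nabla\zeta_\pm}+\tau^{-1}\abs{\nabla^2\zeta_\pm}\leq C\Theta$, where $\Theta=1$ if $p>2$ and $\Theta=\lambda^\beta$ if $p<2$.
In this step constants may depend on~$\eps$ but not on $M$ or~$\tau$.
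For large~$M$ the ratio $\Theta/\lambda$ is small, so $\nabla v_\pm\neq0$.
The linearization of~$N$ at~$MW$ is again~$L$, and Taylor's formula with~\eqref{eq:W} gives $\abs{N(v_\pm)-L\zeta_\pm}\leq C\tau\Theta^2/\lambda$.

If $p>2$, then~\eqref{eq:transport} yields
\[
\pm N(v_\pm)\leq\tau(-c\eps+C/\tau+C/M).
\]
If $p<2$, we also use $Lh=O(\tau)$ and $L\lambda^{\beta^2}=\tau^2m\lambda^{\beta^2}(\beta^4-\beta^3+O(\tau^{-1}))$ to get
\[
\pm N(v_\pm)\leq\lambda^\beta(-c\eps+C/\tau)+\tau\bigl(-c\lambda^{\beta^2}+C+C\lambda^{2\beta-1}\bigr).
\]
Since $\beta^2>\max(0,2\beta-1)$, in both cases
\begin{equation}\label{eq:super}
\pm\dive(\sigma J(\nabla v_\pm))\leq0\quad\text{in }Q
\end{equation}
for large~$M$ and~$\tau$.

\textbf{Step 4: currents on the sphere.}
Let $q_\pm=-\sigma J(\nabla v_\pm)\cdot e_1$ on $Q\cap\pa B$.
There $y=(\varphi_1,\tau x_2+\psi_1)+O(\tau^{-1})$, and as $\tau\to\infty$,
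\[
J(\nabla v_\pm)=M^{p-1}J(\nabla W_0)+\lambda^{p-2}A(\nabla W_0)\nabla\zeta_\pm+O(M^{p-3}\Theta^2)+o(1).
\]
Up to terms which are~$o(1)$,
\[
\nabla\zeta_\pm=
\begin{cases}
\mp\eps\nabla_ys+k_0^{-1}\pa_2g\,\nabla_y\alpha+\nabla_zg&\text{if }p>2,\\
\beta\lambda^\beta ba_\pm\nabla_ys+O(M^{\beta^2})&\text{if }p<2.
\end{cases}
\]
We average in~$y_2$ using~\eqref{eq:means}; the vector~$\nabla_zg$ contributes nothing to the first component.
Modulo bounded terms which tend to zero weak-$*$ as $\tau\to\infty$, we obtain
\[
q_\pm=
\begin{cases}
\pm\eps\kappa M^{p-2}+O(M^{p-3})&\text{if }p>2,\\
-\kappa(g\pm C_0\eps)+O(M^{\beta^2-\beta})&\text{if }p<2.
\end{cases}
\]
Here $\kappa=\sigma\langle me^{(p-2)s}\rangle|_{y_1=\varphi_1}$ in the first case and $\kappa=\sigma\beta b\langle m\rangle$ in the second.
It is smooth, positive and independent of $g,\eps,M$.
If $p<2$, choose $g=q/\kappa$.
For large~$M$, compactness of the trace now gives
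\begin{equation}\label{eq:flux}
\pm\int_\Sigma(q+q_\pm)\phi\geq-(C\eps+o(1))\norm\phi\quad\text{for all }\phi\geq0,
\end{equation}
with~$C$ independent of~$\eps$.

\textbf{Step 5: comparison.}
Let $d=C_0\eps$ if $p>2$ and $d=0$ if $p<2$.
On $Q\cap\pa B$ the functions $r_\pm=v_\pm-h\mp d$ are $O(\tau^{-1})$, with gradients bounded in~$\tau$.
Extend them to $x_1<0$ by $(1+\tau x_1)_+r_\pm|_{x_1=0}$.
Redefine $v_\pm=h\pm d+\eta r_\pm$ in all of~$\Omega$, where $0\leq\eta\leq1$ is a fixed cutoff which is one near $\bar\omega\cap\bar B$ and is supported where~$r_\pm$ is defined.
This does not change~$v_\pm$ in $\bar\omega\cap\bar B$.
We still have $v_-\leq v_+$, and $\nabla v_\pm\to\nabla h$ in $L^p(\Omega\setminus B)$.

Let~$u$ minimize the energy in $\frac12(v_++v_-)+W^{1,p}_0(\omega)$.
It is a solution in~$\omega$ and equals~$h$ on $\pa\Omega\setminus U$.
Take $\phi=(u-v_+)_+$ as a test function.
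Integrating by parts in~$B$ and using \eqref{eq:super}, \eqref{eq:q} and~\eqref{eq:flux}, we find for large~$\tau$ that
\[
\int_\Omega\sigma(J(\nabla u)-J(\nabla v_+))\cdot\nabla\phi=-\int_\Omega\sigma J(\nabla v_+)\cdot\nabla\phi\leq C\eps\norm\phi.
\]
The integrand on the left is non-negative, so we may discard~$B$.
By~\eqref{eq:b}, and H\"older's inequality if $p<2$, what remains is at least $c\min(\norm\phi^2,\norm\phi^p)$, with~$c$ independent of~$\eps$.
Hence $\norm\phi\to0$ as $\eps\to0$.
The same holds for $(v_--u)_+$.
Outside~$B$ both~$v_\pm$ tend to~$h$ in~$W^{1,p}$ as $\tau\to\infty$ and then $\eps\to0$.
The part of~$u$ between the barriers is thus close to~$h$ in~$L^p$, and so $u\to h$ in $L^p(\Omega\setminus B)$.

It remains to upgrade this to convergence of gradients in $\Omega\setminus U$.
Let~$h_0$ be the function~$h$ before mollification.
Take a smooth $0\leq\eta_0\leq1$ which equals one outside a compact subset of~$U$, and vanishes near $K\cup\bar B$ and wherever the boundary values were changed.
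The function $\eta_0^p(u-h_0)$ is a test function for both~$u$ and~$h_0$.
Testing the equation for~$u$ bounds $\eta_0\nabla u$ in~$L^p$, and subtracting the two equations gives
\[
\int\sigma\eta_0^p(J(\nabla u)-J(\nabla h_0))\cdot\nabla(u-h_0)\leq C\norm{u-h_0}_{L^p(\Omega\setminus B)}\to0.
\]
By~\eqref{eq:b}, $u\to h_0$ in $W^{1,p}(\Omega\setminus U)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:runge}]
Let $K_0\subset U$ be compact and $\bar B(y,2r)\subset U$.
By lemma~\ref{lem:step} we can replace $\bar B(y,r)$ by the two balls $\bar B(y\pm\frac r2e_1,\frac{3r}5)$, whose interiors cover a diameter.
We then replace each of these by a thin neighbourhood of its diameter in the direction~$e_2$.
Since $(\frac12)^2+(\frac35)^2<(\frac45)^2$, this shows that
\[
K_0\cup\bar B(y,r)\prec K_0\cup\bar B(y,4r/5)\prec K_0\cup\bar B(y',r)\quad\text{if }\abs{y-y'}\leq r/5.
\]
Cover~$K$ by finitely many balls of a small radius~$r$, and move them one at a time along paths in~$U$ until they lie outside~$\bar\Omega$.
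\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:entire}]
Choose a compact neighbourhood~$K_1$ of~$K$ with connected complement inside the domain of the function, and cut the function off outside a neighbourhood of~$K_1$.
Apply theorem~\ref{thm:runge} with $U=\R^n\setminus K_1$ and with~$\Omega$ a large ball.
Interior regularity gives convergence in~$C^1(K)$.
Repeat this on an increasing sequence of balls, with summable errors.
\end{proof}

\section{Detecting inclusions}\label{sec:inclusions}

In the linear theory Runge approximation moves measurements through a region where the conductivity is known, an idea going back to Kohn and Vogelius~\cite{KV}.
Here is a version which uses only energies.

\begin{lemma}\label{lem:transfer}
Let $\sigma,\sigma'$ be admissible, with $E_\sigma\leq E_{\sigma'}$ on~$\Dat$.
Let~$B_*$ be a ball centred on~$\Gamma$ with $B_*\cap\pa\Omega\subset\Gamma$, and let $V\subset\Omega$ be a connected open set containing $B_*\cap\Omega$.
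Suppose that $\sigma=\sigma'$ in~$V$ and that this function extends to a smooth positive function on $V\cup B_*$.
Then for every $v\in X_{\sigma'}\cap W^{1,p}_0(\Omega)$ there is $h\in W^{1,p}_0(\Omega)$ with $h=v$ in~$V$ and $\En_\sigma(h)\leq\En_{\sigma'}(v)$.
\end{lemma}

\begin{proof}
Let $K\subset V\cup B_*$ be a connected compact set not contained in~$\bar\Omega$, and let $\eta\in C_c^\infty(V\cup B_*)$ equal one near~$K$.
Let~$h$ minimize~$\En_\sigma$ in $v+W^{1,p}_0(\Omega\setminus K)$; the competitor~$\eta v$ has finite energy.
Given $\phi\in C_c^\infty(\Omega\setminus K)$, choose a connected neighbourhood~$U$ of~$K$ in which $\eta=1$ and $\phi=0$, and take~$u_k$ from theorem~\ref{thm:runge}.

The function $w_k=\eta(u_k+\phi)+(1-\eta)v$ has the same trace as~$u_k$, and this trace lies in~$\Dat$.
Hence $\En_{\sigma'}(w_k)-\En_\sigma(u_k)\geq0$.
The integrals over~$U$ cancel, so we may let $k\to\infty$ to obtain
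\[
\En_{\sigma'}\bigl(\eta(h+\phi)+(1-\eta)v\bigr)\geq\En_\sigma(h).
\]
Letting $\phi\to v-h$ gives $\En_\sigma(h)\leq\En_{\sigma'}(v)$.
Finally let~$K$ exhaust $V\cup B_*$ and take a weak limit of the functions~$h$.
\end{proof}

\begin{lemma}\label{lem:interface}
In the situation of lemma~\ref{lem:transfer}, let a cylinder $O\Subset\Omega$ be divided by a Lipschitz graph into $O\cap V$ and a second part~$O^-$.
Then neither of the following holds in~$O^-$:
\begin{enumerate}
\item $\sigma'=0$ and $\sigma>0$;
\item $\sigma'$ is bounded and $\sigma=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of them holds, and take $v\in C_c^\infty(O)$ which is not constant on the graph.
The function~$h$ of lemma~\ref{lem:transfer} satisfies $\int_{O^-}\sigma\abs{\nabla h}^p\leq\int_{O^-}\sigma'\abs{\nabla v}^p$.
In either case~$h$ is constant in~$O^-$, although its trace on the graph is that of~$v$.
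\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:test}]
If $D\subset C$, the conductivities are ordered, and so are the energies.
Otherwise~$D$ meets the connected set $\Omega\setminus\bar C$.
A component~$V$ of $\Omega\setminus(\bar C\cup\bar D)$ adjacent to~$\Gamma$ then has a boundary point in $\pa D\setminus\bar C$.
If this point is on~$\pa D_0$, then $E_C^0\leq E_\sigma$ fails by part~(1) of lemma~\ref{lem:interface}.
If it is on~$\pa D_\infty$, then $E_\sigma\leq E_C^\infty$ fails by part~(2).
\end{proof}

\section{Determining the background conductivity}\label{sec:background}

The aim of this section is the following local result, from which theorem~\ref{thm:main} will follow by layer stripping.

\begin{proposition}\label{prop:local}
Let $\Omega_1,\Omega_2$ be bounded Lipschitz domains which coincide in a ball~$B_0$ centred at a boundary point~$x_0$.
If $p<2$, assume that $\Omega_1=\Omega_2$.
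Suppose that $\Gamma=B_0\cap\pa\Omega_j$ is smooth, and let~$\sigma_j$ be admissible in~$\Omega_j$ and smooth up to~$\Gamma$ near~$x_0$.
If $\Lambda_{\sigma_1}^\Gamma=\Lambda_{\sigma_2}^\Gamma$, then $\sigma_1=\sigma_2$ near~$x_0$.
\end{proposition}

We shrink~$B_0$ so that each~$\sigma_j$ has a smooth positive extension near~$\bar B_0$.
An index~$j$ refers to~$\sigma_j$, and $E$ and~$\Lambda$ denote the common data on~$\Dat$.
The outer normal is~$\nu$.

Call $f\in\Dat$ a \emph{peak} if it is smooth and attains its maximum only at~$x_0$, with value zero and non-degenerate Hessian.
By the strong maximum principle and Hopf's lemma, $u_j=u_j^f$ then has $\pa_\nu u_j(x_0)>0$, so it is smooth near~$x_0$.
To prove the proposition it is enough to find a peak for which
\begin{equation}\label{eq:goal}
u_1=u_2\quad\text{near }x_0.
\end{equation}
Indeed, equality of the boundary currents then gives $\sigma_1=\sigma_2$ on~$\Gamma$ near~$x_0$, and the two equations give $\nabla u_1\cdot\nabla(\sigma_1/\sigma_2)=0$.

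\subsection{Artificial inclusions}

A \emph{cut} is a compact connected Lipschitz hypersurface $H\subset\bar\Omega_1$, with non-empty boundary $H\cap\Gamma$, which has a bi-Lipschitz collar $H\times(-1,1)$ in~$\bar\Omega_1$ and divides~$\Omega_1$ into two open \emph{sides}.
We require one side to have its closure in~$B_0$.
A \emph{shell} is a thin collar $S=H\times(-\delta,\delta)$.

\begin{lemma}\label{lem:screen}
For every shell~$S$ there are $F_k\in\Dat$ such that $\abs{\nabla u_1^{F_k}}\to\infty$ in measure in~$S$.
Outside any neighbourhood of~$\bar S$ we have $u_1^{F_k}\to0$ in~$W^{1,p}$, and $F_k=0$ for large~$k$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:wolff}, with an axis missing~$\bar B_0$, gives a solution~$h$ in~$B_0$ without critical points.
Let~$U_k$ be the $1/k$-neighbourhood of the two faces $H\times\{\pm\delta\}$.
Its components meet the exterior of~$\Omega_1$.
Apply theorem~\ref{thm:runge}, with error~$1/k$, to a function which is~$kh$ in~$S$ and zero outside $S\cup U_{2k}$.
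\end{proof}

We call~$(F_k)$ a \emph{screen} on~$S$.
Put $\Br_j^k(v)=\int\sigma_j\br(\nabla u_j^{F_k},\nabla v)$.
Among functions with trace $f\in\Dat$, this functional is minimized by $u_j^{F_k+f}-u_j^{F_k}$.
The minimum is
\begin{equation}\label{eq:I}
I_k(f)=E(F_k+f)-E(F_k)-p\langle\Lambda F_k,f\rangle,
\end{equation}
which does not depend on~$j$.
By~\eqref{eq:b}, the shell behaves in~$\Br_1^k$ like a superconductor if $p>2$ and like an insulator if $p<2$.
We know nothing about~$u_2^{F_k}$, and will use only that it produces the same numbers~\eqref{eq:I}.

\subsection{The case $p>2$}

For $f,g\in\Dat$ we have
\begin{equation}\label{eq:clarkson}
c\,\En_j(u_j^{f+g}-u_j^f-u_j^g)\leq E(f+g)+E(f-g)-2E(f)-2E(g).
\end{equation}
To see this, let $v_\pm=\frac12(u_j^{f+g}\pm u_j^{f-g})$.
By Clarkson's inequality $\abs{\xi+\eta}^p+\abs{\xi-\eta}^p\geq2\abs\xi^p+2\abs\eta^p$, the right side is at least $2(\En_j(v_+)-E(f))+2(\En_j(v_-)-E(g))$.
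By~\eqref{eq:b} these terms control $\En_j(v_+-u_j^f)$ and $\En_j(v_--u_j^g)$.

\begin{lemma}\label{lem:order}
Let $P,P'$ be sides of cuts $H,H'$, with $\bar P\cap\bar P'=\emptyset$.
Let $f\in\Dat$ satisfy $u_1^f=0$ on~$H$ and $f\leq0$ on $\pa\Omega_1\setminus\bar P$, and let $f'\in\Dat$ satisfy the same conditions for $H',P'$.
Then $\min(u_2^f,u_2^{f'})\leq0$.
\end{lemma}

\begin{proof}
Let $\eps>0$.
Since $u_1^f=0$ on~$H$, there is a Lipschitz function $0\leq\eta\leq1$, equal to zero near~$H$ and to one outside a thin collar, with $\norm{\eta u_1^f-u_1^f}_{W^{1,p}}<\eps$.
Put $\phi=(\eta f)_+$, which is supported in~$\bar P$.
Take a screen~$(F_k)$ on a shell~$S$ near whose closure~$\eta$ vanishes.
Define $\phi',S',F_k'$ in the same way for~$f'$.

\textbf{Step 1.}
We have $I_k(\pm\eta f)\leq\Br_1^k(\pm\eta u_1^f)\to\En_1(\eta u_1^f)$.
For the pair $(F_k,\eta f)$ the right side of~\eqref{eq:clarkson} is $I_k(\eta f)+I_k(-\eta f)-2E(\eta f)$, so its upper limit tends to zero with~$\eps$.
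Hence, by the comparison principle,
\begin{equation}\label{eq:lower}
u_2^{F_k+\phi}-u_2^{F_k}\geq u_2^{F_k+\eta f}-u_2^{F_k}=u_2^f+r_k,\qquad\lim_{\eps\to0}\limsup_{k\to\infty}\norm{r_k}_{L^p}=0.
\end{equation}

\textbf{Step 2.}
We claim that $b_k=u_1^{F_k+\phi}-u_1^{F_k}$ tends to zero in $W^{1,p}(\Omega_1\setminus P)$.
The competitor $(\eta u_1^f)_+$ shows that $\Br_1^k(b_k)$ is bounded.
By~\eqref{eq:b}, the sequence~$(b_k)$ is bounded in~$W^{1,p}$ and $\nabla b_k\to0$ in measure in~$S$.
Pass to a subsequence with weak limit~$b$.
Then~$b$ is constant in~$S$, and the constant is zero because~$\phi$ vanishes there.

The function~$b1_P$ has trace~$\phi$, and it is a limit of functions with this trace which vanish near~$\bar S$.
Therefore $\limsup\Br_1^k(b_k)\leq\int_P\sigma_1\abs{\nabla b}^p$.
By lower semicontinuity away from~$\bar S$, the part of $\Br_1^k(b_k)$ coming from~$P$ already has lower limit at least this large.
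The remaining part thus tends to zero, and the claim follows.

\textbf{Step 3.}
Let $g\in\{F_k,F_k+\phi\}$ and $g'\in\{F_k',F_k'+\phi'\}$.
By step~2, $u_1^g\to0$ away from $\bar P\cup\bar S$, and likewise for~$g'$.
Take fixed cutoffs $\chi,\chi'$ with disjoint supports, equal to one near these two sets and with gradients supported in~$B_0$.
The competitors $\chi u_1^g\pm\chi'u_1^{g'}$ give $E(g\pm g')\leq E(g)+E(g')+o(1)$.
Combined with~\eqref{eq:clarkson}, this yields
\begin{equation}\label{eq:add}
E(g+g')=E(g)+E(g')+o(1),\qquad\norm{u_2^{g+g'}-u_2^g-u_2^{g'}}_{W^{1,p}}\to0.
\end{equation}

\textbf{Step 4.}
Let $v=u_2^{F_k+F_k'+\phi}$ and $v'=u_2^{F_k+F_k'+\phi'}$.
As $\phi,\phi'\geq0$ have disjoint supports, $\min(v,v')$ has trace $F_k+F_k'$ and $\max(v,v')$ has trace $F_k+F_k'+\phi+\phi'$.
By~\eqref{eq:add},
\begin{align*}
\En_2(\min(v,v'))+\En_2(\max(v,v'))&=\En_2(v)+\En_2(v')\\
&=E(F_k+F_k')+E(F_k+F_k'+\phi+\phi')+o(1).
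\end{align*}
So the excess energy of $\min(v,v')$ tends to zero, and $\min(v,v')-u_2^{F_k+F_k'}\to0$ in~$W^{1,p}$.
Using~\eqref{eq:add} again, we get
\[
\min\bigl(u_2^{F_k+\phi}-u_2^{F_k},\,u_2^{F_k'+\phi'}-u_2^{F_k'}\bigr)\to0\quad\text{in }L^p.
\]
Now apply~\eqref{eq:lower} to both entries and let $\eps\to0$.
\end{proof}

We use this lemma to match points of the two domains through the values of linearized solutions, in the spirit of the Poisson embedding~\cite{LLS}.
The algebra in step~4 below is as in \cite[Section~3]{CF} and~\cite{LL}.

\begin{proof}[Proof of proposition~\ref{prop:local} for $p>2$]
Fix a peak~$f$ and work in a small box of boundary normal coordinates in which both~$u_j$ decrease inwards at a positive rate.
For small $c>0$, the level set $\Sigma_j(c)=\{u_j=-c\}$ in this box is a graph over the disc $\{f\geq-c\}$.
It is a cut in~$\Omega_j$, it depends continuously on smooth perturbations of~$f$, and it shrinks to~$x_0$ as $c\to0$.

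\textbf{Step 1: linearization.}
Let $h\in C_c^\infty(\Gamma)$.
The quotients $v_\eps=(u_j^{f+\eps h}-u_j)/\eps$ are bounded by~$\norm h_\infty$.
Along subsequences they converge smoothly near~$x_0$ to a solution~$v_j^h$ of
\[
L_jv\coloneqq\dive(\sigma_jDJ(\nabla u_j)\nabla v)=0,\qquad v|_\Gamma=h.
\]
The limit is unique and linear in~$h$ (compare \cite[Section~2]{QXZZ}).
Indeed, let $\mathcal Q(v)=\int\sigma_jDJ(\nabla u_j)\nabla v\cdot\nabla v$.
The function~$v_\eps$ minimizes $\eps^{-2}\int\sigma_j\br(\nabla u_j,\eps\nabla v)$ among functions with trace~$h$.
Since $p>2$, this functional is at least~$c\mathcal Q(v)$, and for fixed $v\in X_{\sigma_j}$ it tends to $\frac p2\mathcal Q(v)$ by dominated convergence.
Its integrands are convex and converge locally uniformly, so it is also asymptotically weakly lower semicontinuous.
Hence~$v_\eps$ converges weakly, in the Hilbert space defined by~$\mathcal Q$, to the element of least norm in the closure of the functions with trace~$h$.
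That element is linear in~$h$.

\textbf{Step 2: jets.}
The pairs $(\nabla v_j^h,\nabla^2v_j^h)(x_0)$ fill the hyperplane given by the equation $L_jv(x_0)=0$.
To see this, make an affine change of variables so that $x_0=0$, the principal part of~$L_j$ at~$0$ is~$\Delta$, and the tangent half-space is $\{x_n>0\}$.
Take for~$h$ the real and imaginary parts of $e^{i\xi\cdot x'/\delta}$ times a fixed cutoff.
The functions $v_j^h(\delta x)$ are bounded, so as $\delta\to0$ they converge locally smoothly to the corresponding parts of $e^{i\xi\cdot x'-\abs\xi x_n}$.
The jets of these exponentials span all harmonic jets, since an identity $P_1(i\xi)=\abs\xi P_2(i\xi)$ between polynomials forces $P_1=P_2=0$.
Thus the rank is maximal for small~$\delta$.
By continuity, a fixed finite-dimensional space of functions~$h$ produces the whole hyperplane at every point near~$x_0$, with uniform bounds.

\textbf{Step 3: matching points.}
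We claim that
\begin{equation}\label{eq:max}
\max_{\Sigma_1(c)}v_1^h=\max_{\Sigma_2(c)}v_2^h.
\end{equation}
Let~$\mu$ exceed the left side.
For small $\eps>0$ the solution $u_1^{f+\eps h}+c-\eps\mu$ is negative on~$\Sigma_1(c)$.
Its zero set in the box is therefore a cut lying strictly inside~$\Sigma_1(c)$.
Apply lemma~\ref{lem:order} to the data $f+\eps h+c-\eps\mu$ and $-c-f$, with the inner side of this cut and the outer side of~$\Sigma_1(c)$.
We get $u_2^{f+\eps h}\leq-c+\eps\mu$ wherever $u_2<-c$, and by continuity on~$\Sigma_2(c)$.
So the right side of~\eqref{eq:max} is at most~$\mu$, and symmetry proves the claim.

Let~$c$ be small and $x\in\Sigma_1(c)$.
By step~2 there is~$h$ such that $\nabla v_1^h(x)=0$ and $\nabla^2v_1^h(x)=-I$ on $T_x\Sigma_1(c)$, with a uniform~$C^3$ bound.
Then~$x$ is the only maximum point of~$v_1^h$ on~$\Sigma_1(c)$.
Let~$y$ be a maximum point of~$v_2^h$ on~$\Sigma_2(c)$.
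For every $g\in C_c^\infty(\Gamma)$, equation~\eqref{eq:max} gives
\[
v_2^h(y)+tv_2^g(y)\leq\max_{\Sigma_1(c)}(v_1^h+tv_1^g)=v_1^h(x)+tv_1^g(x)+o(t),
\]
with equality at $t=0$.
Hence $v_2^g(y)=v_1^g(x)$.

By step~2 we can choose $g_1,\dots,g_n$ so that $Y_j=(v_j^{g_1},\dots,v_j^{g_n})$ is a coordinate system at~$x_0$ for both~$j$.
Then $y=\Phi(x)$, where $\Phi=Y_2^{-1}\circ Y_1$.
This is a local diffeomorphism from~$\bar\Omega_1$ to~$\bar\Omega_2$ which fixes~$\Gamma$ pointwise.
It satisfies $u_1=u_2\circ\Phi$ and $v_1^g=v_2^g\circ\Phi$ for all~$g$.

\textbf{Step 4: rigidity.}
Both~$L_1$ and the pullback of~$L_2$ annihilate every~$v_1^g$, so by step~2 they are proportional.
Writing $A_j=A(\nabla u_j)$, we get $D\Phi\,A_1D\Phi^T=\lambda A_2\circ\Phi$ with $\lambda>0$.
Since $\nabla u_1=D\Phi^T(\nabla u_2\circ\Phi)$ and
\[
I=A_j-\frac{p-2}{p-1}\,\frac{A_j\nabla u_j\otimes A_j\nabla u_j}{A_j\nabla u_j\cdot\nabla u_j},
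\]
it follows that $D\Phi\,D\Phi^T=\lambda I$.
A conformal map which fixes a hypersurface pointwise and preserves its sides is the identity.
This follows from Liouville's theorem if $n\geq3$, and from boundary uniqueness for holomorphic functions if $n=2$.
Thus~\eqref{eq:goal} holds.
\end{proof}

\subsection{The case $p<2$}

Now $\Omega_1=\Omega_2=\Omega$.
For a side~$P$ of a cut, let $E_j(v;P)$ be the infimum of $\int_P\sigma_j\abs{\nabla w}^p$ over $w\in W^{1,p}(P)$ with $w=v$ on $\pa P\cap\pa\Omega$.
This is the energy in~$P$ when the cut is insulated.

\begin{lemma}\label{lem:split}
Let $P,P'$ be the two sides of a cut.
There is a measurable $\theta\colon\Omega\to[0,1]$ such that
\[
E_1(v;P)\leq\int_\Omega\theta\sigma_2\abs{\nabla v}^p,\qquad E_1(v;P')\leq\int_\Omega(1-\theta)\sigma_2\abs{\nabla v}^p
\]
for all bounded $v\in X_{\sigma_2}$ with trace in~$\Dat$.
\end{lemma}

\begin{proof}
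Take a screen on a shell~$S$, and a Lipschitz function $0\leq\chi\leq1$ which is one in $P\setminus S$ and zero in $P'\setminus S$.
By~\eqref{eq:b} and dominated convergence, $I_k(\chi)\leq\Br_1^k(\chi)\to0$.
So $b_k=u_2^{F_k+\chi}-u_2^{F_k}$ satisfies $\Br_2^k(b_k)\to0$.
By comparison $0\leq b_k\leq1$, and we may assume that $b_k\to\theta_S$ weak-$*$.

For $\lambda>1$, convexity and~\eqref{eq:b} give $\br(\xi,\eta+\eta')\leq\br(\xi,\lambda\eta)+C_\lambda\br(\xi,\eta')$.
Clarkson's inequality for $p<2$ reads $\br(\xi,\eta)+\br(\xi,-\eta)\leq2\abs\eta^p$.
With the competitors~$\pm b_kv$ we obtain
\[
I_k(\chi v)+I_k(-\chi v)\leq2\lambda^p\int b_k\sigma_2\abs{\nabla v}^p+C_{\lambda,v}\Br_2^k(b_k).
\]
On the other hand, $\nabla u_1^{F_k}\to0$ in~$L^p$ outside the shell~$2S$ of twice the thickness.
Hence $\liminf I_k(\pm\chi v)\geq E_1(v;P\setminus\overline{2S})$, and
\[
E_1(v;P\setminus\overline{2S})\leq\int\theta_S\sigma_2\abs{\nabla v}^p.
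\]
The same argument with $1-\chi$ and $1-b_k$ applies to~$P'$.
Let the shell shrink and let~$\theta$ be a weak-$*$ limit of the functions~$\theta_S$.
The left sides tend to $E_1(v;P)$, because their minimizers are bounded by~$\norm v_\infty$ and have a locally weak limit which is admissible in~$P$.
\end{proof}

For $n\geq3$ we use the local boundary rigidity theorem of Stefanov, Uhlmann and Vasy \cite[Theorem~1.1]{SUV}.
It states that if two smooth conformal metrics on a compact manifold of dimension at least three both make the boundary strictly convex at~$x_0$, and give the same distances between boundary points near~$x_0$, then they agree near~$x_0$.

\begin{proof}[Proof of proposition~\ref{prop:local} for $p<2$ and $n\geq3$]
\textbf{Step 1: two metrics.}
Take a peak of the form $f=f_0(x'/r)-f_0(0)$ in coordinates on~$\Gamma$ centred at~$x_0$, with $f_0\in C_c^\infty$ fixed and~$r$ small.
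Put $\rho_j=\abs{\nabla u_j}$.
The boundary gradient estimate gives $0<\pa_\nu u_j(x_0)\leq C/r$.
At~$x_0$ the equation reads $(p-1)\pa_\nu^2u_j=-\Delta_\Gamma f+O(\pa_\nu u_j)$, and $-\Delta_\Gamma f\geq cr^{-2}$.
Thus $\pa_\nu\log\rho_j(x_0)\geq c/r-C$.
For small~$r$ the boundary is therefore strictly convex at~$x_0$ for both metrics $\rho_j^2dx^2$.

Let~$d_j$ be their distance functions in a small smooth neighbourhood of~$x_0$ in~$\bar\Omega$.
We will show that $d_2(a,b)\leq d_1(a,b)$ for distinct $a,b\in\Gamma$ near~$x_0$.

\textbf{Step 2: a ribbon.}
Let $\gamma\colon[0,1]\to\bar\Omega$ be the minimizing geodesic of the first metric from~$a$ to~$b$, so that $\rho_1\abs{\dot\gamma}=d_1(a,b)$.
It meets~$\Gamma$ only at its ends, and does so transversally.
Its direction is nearly constant and nearly tangent to~$\Gamma$, while~$\nabla u_1$ is nearly normal.
So its projection to~$\Gamma$ along the flow of~$\nabla u_1$ is an embedded arc.
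Since $\dim\Gamma\geq2$, there is a function~$y_1$ near this arc which vanishes on it and has $dy_1\neq0$.
Extend it so that $\nabla u_1\cdot\nabla y_1=0$.
Complete it to coordinates $(t,y_1,y')$ near~$\gamma$ in which $\gamma(t)=(t,0,0)$ and~$\Omega$ is given by $0<t<1$.

Let~$\mathsf j$ be the Euclidean volume density in these coordinates, and define $\kappa(t)>0$ by $\kappa\,\mathsf j\,\sigma_1\rho_1^p=1$ on~$\gamma$.
Put
\[
P=\{0<t<1,\ \abs{y_1}<\eps\kappa(t)(\delta-\abs{y'})\}.
\]
Its lateral boundary~$H$ is a cut.
Let~$P'$ be the other side and take~$\theta$ from lemma~\ref{lem:split}.
We will let $\eps\to0$ and then $\delta\to0$.

\textbf{Step 3: the energy outside the ribbon.}
On~$H$ we have $J(\nabla u_1)\cdot\nu=O(\eps)$.
If $\phi\in W^{1,p}(P')$ has finite energy and vanishes on~$\pa\Omega$, then
\[
\int_{P'}\sigma_1\bigl(\abs{\nabla(u_1+\phi)}^p-\rho_1^p\bigr)=p\int_H\sigma_1J(\nabla u_1)\cdot\nu\,\phi+\int_{P'}\sigma_1\br(\nabla u_1,\nabla\phi).
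\]
Let~$\mu$ be the $L^p$ norm of~$\nabla\phi$ on the two sets $P'\cap\{\abs{y'}<\delta,\ 0<\pm y_1<\delta\}$.
These are Lipschitz uniformly in~$\eps$, and~$\phi$ vanishes on their ends, so $\int_H\abs\phi\leq C_\delta\mu$.
The right side above is therefore at least $-C_\delta\eps\mu+c\min(\mu^2,\mu^p)\geq-C_\delta'\eps^2$.
Hence $E_1(u_2;P')\geq\int_{P'}\sigma_1\rho_1^p-C_\delta'\eps^2$.
Since~$u_1$ and~$u_2$ have the same total energy, the second inequality of lemma~\ref{lem:split} gives
\[
\int_\Omega\theta\sigma_2\rho_2^p\leq\int_P\sigma_1\rho_1^p+C_\delta'\eps^2.
\]

\textbf{Step 4: the energy inside the ribbon.}
The function $v=(d_2(a,b)-d_2(a,\cdot))_+$ is supported near~$x_0$ and has $\abs{\nabla v}\leq\rho_2$.
By step~3 and the first inequality of lemma~\ref{lem:split},
\begin{equation}\label{eq:ribbon}
E_1(v;P)\leq\int_P\sigma_1\rho_1^p+C_\delta'\eps^2.
\end{equation}
Foliate~$P$ by the curves $t\mapsto(t,\eps\kappa(t)\eta_1,\eta')$, where~$\eta$ ranges over $\Pi=\{\abs{\eta_1}+\abs{\eta'}<\delta\}$.
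Then $\sigma_1\rho_1^p\,dx=(1+o(1))\eps\,dt\,d\eta$.
A competitor~$w$ for $E_1(v;P)$ changes by $d_2(a,b)+o(1)$ along almost every curve, and the speed of the curve in the first metric is $d_1(a,b)+o(1)$.
By Jensen's inequality,
\[
\int_P\sigma_1\abs{\nabla w}^p=(1+o(1))\eps\int_\Pi\int_0^1\frac{\abs{\nabla w}^p}{\rho_1^p}\,dt\,d\eta\geq(1+o(1))\eps\abs\Pi\Bigl(\frac{d_2(a,b)}{d_1(a,b)}\Bigr)^p.
\]
The right side of~\eqref{eq:ribbon} is $(1+o(1))\eps\abs\Pi$.
Hence $d_2(a,b)\leq d_1(a,b)$, and equality follows by symmetry.

The theorem of~\cite{SUV} now gives $\rho_1=\rho_2$ near~$x_0$, that is, $(\nabla u_1+\nabla u_2)\cdot\nabla(u_1-u_2)=0$.
The field $\nabla u_1+\nabla u_2$ is transversal to~$\Gamma$, where $u_1=u_2$.
This proves~\eqref{eq:goal}.
\end{proof}

In the plane we cut along a current line and pass to the conjugate exponent $p'=p/(p-1)>2$.

\begin{proof}[Proof of proposition~\ref{prop:local} for $p<2$ and $n=2$]
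\textbf{Step 1: choice of data.}
Let~$\mathsf t$ be a unit tangent field on~$\Gamma$.
We need a bounded $f\in\Dat$, smooth near~$x_0$, such that $u=u_1^f$ satisfies
\begin{equation}\label{eq:jet}
\pa_{\mathsf t}u>0,\qquad\pa_\nu u=0,\qquad\pa_{\mathsf t}\pa_\nu u>0\quad\text{at }x_0.
\end{equation}
A smooth elliptic equation has a local solution with any $2$-jet compatible with it \cite[Chapter~14, \S3]{Ta}.
So there is a local solution~$h$ with~\eqref{eq:jet}.
Cut it off and apply theorem~\ref{thm:runge} with~$U$ an annulus around~$x_0$.
After truncating the data at a high level, we get bounded $f_k\in\Dat$ which equal~$h$ near~$x_0$, with $u_1^{f_k}\to h$ smoothly near~$x_0$.

Let $g\geq0$ be smooth, non-zero and supported close to~$x_0$ but away from it.
For small~$\abs\eps$, the quotient $(u_1^{f_k+\eps g}-u_1^{f_k})/\eps$ is bounded and non-negative.
Near~$x_0$ it solves a linear equation which is smooth and elliptic uniformly in~$k$ and~$\eps$.
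By Hopf's lemma its normal derivative at~$x_0$ is at most $-c<0$.
The intermediate value theorem gives $\eps_k\to0$ such that $f=f_k+\eps_kg$ satisfies~\eqref{eq:jet} for large~$k$.

\textbf{Step 2: two caps.}
Both $u_j=u_j^f$ are smooth near~$x_0$, since $\pa_{\mathsf t}f(x_0)>0$, and they have the same boundary current~$q$.
Define~$u_j^*$ near~$x_0$ by $u_j^*(x_0)=0$ and $\nabla u_j^*=\mathsf R\,\sigma_jJ(\nabla u_j)$, where~$\mathsf R$ is the rotation taking~$\mathsf t$ to~$\nu$.
Then $\pa_\nu u_j^*>0$ and $\pa_{\mathsf t}u_j^*=-q$.
So~$u_1^*$ and~$u_2^*$ agree on~$\Gamma$, where they have a non-degenerate maximum at~$x_0$.
For small $c>0$ the caps $P_j=\{u_j^*>-c\}\subset\Omega$ are simply connected sides of cuts, with a common base $\Gamma'\subset\Gamma$.

No current of~$u_1$ crosses the cut bounding~$P_1$, so~$u_1$ is the minimizer on each side.
Apply lemma~\ref{lem:split} with $P=P_1$.
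For $v=u_2$ the two left sides add up to~$E(f)$, as do the two right sides, so both inequalities are equalities.
For $\phi\in C_c^\infty(B_0)$ and $t\in\R$, convexity then gives
\[
\int\theta\sigma_2\abs{\nabla(u_2+t\phi)}^p\geq E_1(u_2+t\phi;P_1)\geq\int\theta\sigma_2\abs{\nabla u_2}^p+pt\int_{\Gamma'}q\phi.
\]
Differentiating at $t=0$, we find
\[
\int_\Omega\theta\sigma_2J(\nabla u_2)\cdot\nabla\phi=\int_{\Gamma'}q\phi=\int_{P_2}\sigma_2J(\nabla u_2)\cdot\nabla\phi.
\]
Extend~$u_2^*$ smoothly across~$\Gamma$, and extend $\theta-1_{P_2}$ by zero.
The last identity says that $\theta-1_{P_2}$ is constant along the level lines of~$u_2^*$.
These lines leave~$\Omega$, so $\theta=1_{P_2}$ near~$\bar P_2$.

Applying lemma~\ref{lem:split} to smooth~$v$ supported near~$\bar P_2$, and then using density, we get $E_1(g;P_1)\leq E_2(g;P_2)$ for all traces~$g$ on~$\Gamma'$.
By symmetry equality holds.

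\textbf{Step 3: duality.}
For $\psi\in C_c^\infty(\Gamma')$, let~$\Psi_j$ minimize $\int_{P_j}\sigma_j^{1-p'}\abs{\nabla\Psi}^{p'}$ with trace~$\psi$ on~$\Gamma'$ and zero on the rest of~$\pa P_j$.
Call the minimum~$E_j^*(\psi)$.
For $w\in W^{1,p}(P_j)$ we have $\int_{\Gamma'}w\,\pa_{\mathsf t}\psi=\int_{P_j}\nabla w\cdot\mathsf R\nabla\Psi_j$.
Young's inequality for the last integral is an equality when $\nabla w=\sigma_j^{1-p'}\abs{\nabla\Psi_j}^{p'-2}\mathsf R\nabla\Psi_j$, and such a~$w$ exists because~$P_j$ is simply connected.
Therefore
\[
\frac1{p'}E_j^*(\psi)=\sup_g\Bigl(\int_{\Gamma'}g\,\pa_{\mathsf t}\psi-\frac1pE_j(g;P_j)\Bigr),
\]
and $E_1^*=E_2^*$.
The proposition for the exponent~$p'$, the domains~$P_j$ and the conductivities~$\sigma_j^{1-p'}$ has already been proved.
It gives $\sigma_1=\sigma_2$ near~$x_0$.
\end{proof}

\subsection{From local to global uniqueness}

\begin{proof}[Proof of theorem~\ref{thm:main}]
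By proposition~\ref{prop:local} the conductivities agree near a point $x_*\in\Gamma$.
Let~$G$ be the component of $G_{\sigma_1}\cap G_{\sigma_2}$ adjacent to~$x_*$.
Let~$V$ be the component of the interior of $\{x\in G;\sigma_1(x)=\sigma_2(x)\}$ adjacent to~$x_*$.
Lemma~\ref{lem:transfer} applies to~$V$ with the conductivities in either order.

Suppose that $V\neq G$.
Then there are a ball $B\subset V$ with $\bar B\subset G$ and a point $x_0\in\pa B\cap\pa V$.
By lemma~\ref{lem:transfer}, the two minimal energies in $\Omega\setminus\bar B$ agree for all boundary values which vanish on~$\pa\Omega$.
Proposition~\ref{prop:local}, applied in $\Omega\setminus\bar B$, shows that $\sigma_1=\sigma_2$ near~$x_0$.
This contradicts $x_0\in\pa V$, so $V=G$.

Suppose next that $G\neq G_{\sigma_1}$.
Then some point of~$\pa G$ lies in~$G_{\sigma_1}$, and it must lie on the boundary of an inclusion of~$\sigma_2$.
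This boundary divides a small cylinder $O\Subset G_{\sigma_1}$ into two connected parts.
One part meets~$G$ and hence equals $O\cap G$.
In the other, $\sigma_1$ is bounded and positive while~$\sigma_2$ is identically~$0$ or~$\infty$.
This contradicts lemma~\ref{lem:interface}.
Thus $G=G_{\sigma_1}$, and likewise $G=G_{\sigma_2}$.

Finally, suppose that the types differ at a point of $\pa G\cap\Omega$.
Near this point and outside~$\bar G$, one conductivity is zero and the other is infinite.
Lemma~\ref{lem:interface} excludes this as well.
\end{proof}

\end{document}
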